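\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\hth}{\hat{\theta}}
\newcommand{\vt}{\vartheta}
\newcommand{\I}{\sqrt{-1}}
\newcommand{\spbp}{\sqrt{-1}\partial \bar{\partial}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\arccot}{arccot}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\usepackage{hyperref}
\hypersetup{colorlinks,citecolor=blue}
\begin{document}
\title[The dHYM equation near a large complex structure limit]{The deformed Hermitian Yang-Mills equation near a large complex structure limit}
\author{Claude}
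\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the Leung-Yau-Zaslow correspondence in the generic region of every polarised maximal degeneration of Calabi-Yau manifolds, in all dimensions and for all supercritical phases. Along a subsequence, solutions of the deformed Hermitian Yang-Mills equation for the Ricci-flat metrics converge smoothly over an open set of full measure in the base, and the limit is a special Lagrangian section of the semi-flat mirror. On a family of K3 surfaces we show that the limit can be singular where the Ricci-flat metrics converge smoothly.
\end{abstract}
\maketitle

\section{Introduction}\label{Introsec}
The deformed Hermitian Yang-Mills equation comes from mirror symmetry. On a K\"ahler manifold $(X,\omega)$ of dimension $n\geq 2$, it asks for a form $\chi$ in a given real $(1,1)$-class whose eigenvalues with respect to $\omega$ satisfy
\begin{gather}
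\sum_{j=1}^n \arctan \lambda_j=\hth .
\label{dhym}
\end{gather}
Following the proposal of Strominger-Yau-Zaslow \cite{SYZ}, Leung, Yau and Zaslow arrived at it through the following observation.

\begin{theorem}[Leung-Yau-Zaslow \cite{LYZ}]
Let $\varphi,\psi$ be smooth functions on an open set $U\subset\R^n$, with $D^2\varphi>0$ and $\det D^2\varphi$ constant. On the product of $U$ with a torus, with complex coordinates $x+\I y$, the forms $\omega=\spbp\varphi(x)$ and $\chi=\spbp\psi(x)$ satisfy \eqref{dhym} if and only if the section $\check y=\nabla\psi(x)$ of the dual torus bundle is special Lagrangian, with Lagrangian angle $\hth$, for the Calabi-Yau structure
\begin{gather}
\sum_j dx_j\wedge d\check y_j,\qquad \bigwedge_j d\big(\partial_j\varphi+\I\,\check y_j\big).
\label{mirror}
\end{gather}
\label{lyztheorem}
\end{theorem}

The structure \eqref{mirror} is called the semi-flat mirror. Jacob and Yau \cite{JY} began the study of \eqref{dhym} on compact manifolds, and its solvability is now well understood in the supercritical range
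\begin{gather}
\frac{(n-2)\pi}{2}<\hth<\frac{n\pi}{2}.
\label{range}
\end{gather}
Collins-Jacob-Yau \cite{CJY} solved it given a subsolution with an additional bound on its phase. Pingali \cite{Pin} removed that bound on three-folds, by treating \eqref{dhym} as a Monge-Amp\`ere type equation with coefficients of both signs, and Lin \cite{Lin} removed it in all dimensions. Numerical criteria are proved in \cite{Chen,DP,CLT,CNX,FLZZ}, and the critical phase is treated in \cite{FYZ}.

These results do not say whether the solutions are related to special Lagrangians. Theorem \ref{lyztheorem} needs a torus symmetry, which a Ricci-flat metric on a simply connected compact Calabi-Yau manifold never has. The symmetry is only expected to emerge at a large complex structure limit. There the metrics collapse, and the estimates behind the existence theorems are not uniform. In this paper we prove that the correspondence holds in this limit.

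Let $X_t$, $0<|t|\ll1$, be the fibres of an algebraic family of connected projective $n$-folds over a punctured curve, with a relatively ample line bundle $L$ and an algebraic family of nowhere vanishing holomorphic $n$-forms $\Upsilon_t$. Put $T=|\log|t||$. After a finite base change, the family extends over $t=0$ to a smooth projective total space $\cX$ with reduced simple normal crossing central fibre, carrying a K\"ahler form $\beta$ with $\beta|_{X_t}\in 2\pi c_1(L)$. The central fibre is covered by polydiscs in which $t=z_0\cdots z_k$. In such a polydisc,
\begin{gather}
\zeta_j=-\log z_j\quad(1\leq j\leq k),\qquad \zeta_j=z_j\quad (k<j\leq n)
\label{coords}
\end{gather}
are local coordinates on $X_t$. We multiply $\Upsilon_t$ by the least power of $t$ for which all the coefficients $\Upsilon_t/d\zeta_1\wedge\dots\wedge d\zeta_n$ are holomorphic in the polydiscs. The family is a \emph{maximal degeneration} if this coefficient is non-zero at some point where $n+1$ components meet. To each such point we attach the simplex $\sigma=\{x\in\R^n: x_j>0,\ \sum x_j<1\}$, called a \emph{face}. The faces are the open $n$-cells of the essential skeleton, which is the base of the expected torus fibration. The map $x=\mathrm{Re}\,\zeta/T$ fibres a part of $X_t$ in tori over any compact subset of $\sigma$. The \emph{rescaling} of a function $f$ on this part is
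$$\hat f(x+\I y)=T^{-1}f\big(\zeta=T(x+\I y)\big),\qquad y\in\R^n .$$
We can now state the main result.

\begin{theorem}
Let $X_t$ be a maximal degeneration and let $\omega_t\in2\pi c_1(L)$ be the Ricci-flat metrics. Let $\alpha$ be the class of a smooth closed real $(1,1)$-form on $\cX$, and let $\hth$ satisfy \eqref{range}. Suppose that, along a sequence $t\to0$, Equation \eqref{dhym} has a solution $\chi_t\in\alpha|_{X_t}$ on $(X_t,\omega_t)$.

After passing to a subsequence, every face $\sigma$ contains an open set $U$ of full measure with the following property. There are potentials of $\omega_t$ and $\chi_t$ whose rescalings converge in $L^1_{loc}(\sigma+\I\R^n)$ and in $C^\infty_{loc}(U+\I\R^n)$ to continuous functions $\varphi(x)$ and $\psi(x)$. On $U$, the matrix $D^2\varphi$ is positive definite with constant determinant, and
$$\sum_j\arctan\lambda_j\big((D^2\varphi)^{-1}D^2\psi\big)=\hth .$$
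Thus the graph of $\nabla\psi$ is a smooth special Lagrangian section of the semi-flat mirror over $U$.
\label{maintheorem}
\end{theorem}

\begin{remark}
The regions over compact subsets of the sets $U$ contain all but an arbitrarily small fraction of the volume of $X_t$. If $\alpha=2\pi c_1(N)$ for a line bundle $N$, then the Chern connection, restricted to the torus over $x\in U$, converges to the flat connection $d-\frac{\I}{2}\sum\partial_j\psi(x)\,d\,\mathrm{Im}\,\zeta_j$. So the section records the fibrewise holonomy, as in \cite{LYZ}.
\end{remark}

\begin{remark}
Only the existence of each $\chi_t$ is assumed. No bound, subsolution or stability inequality is required to be uniform in $t$. For any line bundle $N$ on $\cX$ and large $k$, the theorem applies to $N\otimes L^k$. Indeed, if $N\otimes L^{k_0}$ is relatively ample, the sum of $(k-k_0)\omega_t$ and a K\"ahler form in $2\pi c_1(N\otimes L^{k_0})$ is a subsolution as in \cite{CJY}.
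\end{remark}

One might expect $U$ to be the whole locus over which the Ricci-flat metrics converge smoothly, so that the section is singular only where the torus fibration is. This is false, and no choice of $U$ works for all classes.

\begin{theorem}
There is a maximal degeneration of K3 surfaces, and a face $\sigma$, with the following property. For every open disc $B\subset\sigma$ there is a class $\alpha$ in which \eqref{dhym} is solvable on all $(X_t,\omega_t)$ with $\hth=\frac{\pi}{2}$, and such that every limit $\psi$ in Theorem \ref{maintheorem} fails to be differentiable at some point of $B$.
\label{sharptheorem}
\end{theorem}

The part of Theorem \ref{maintheorem} that concerns $\omega_t$ alone is the convergence statement in the metric SYZ conjecture, and we claim no novelty for it. It goes back to Gross-Wilson \cite{GW} for K3 surfaces. It was proved by Li for the Fermat family \cite{LiF} and under a non-archimedean hypothesis \cite{LiNA}, and for further hypersurfaces in \cite{HJMM}. As far as we know, Li has recently obtained the general case using work of Blum and Liu. We give an independent proof, since it is a simpler instance of our argument. The new assertion is the one about $\chi_t$. The closest results known to us concern ordinary Hermitian Yang-Mills connections on collapsing K3 surfaces \cite{DJZ}, and the exactly torus invariant case of \eqref{dhym} \cite{LYZ,CY}.

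As in \cite{LiF}, we obtain smooth convergence from $C^0$ control by Savin's theorem \cite{Sav}. The difficulty is that the potentials can be much smaller than their $L^1$ limit on very thin sets, and the equation does not forbid this locally. We exclude it by a global lower barrier. After some preliminaries in Section \ref{Prelimsec}, we construct in Section \ref{Subsec} a singular strict subsolution which lies below the solution and almost agrees with it on most of $X_t$. In Section \ref{Regsec} we use the strictness to regularise it, by the method of Kiselman \cite{Kis} and Demailly \cite{Dem}. Because of the mixed signs in the equation, it is not evident that this preserves subsolutions; Lemma \ref{convexlem} shows that a penalised version does. Section \ref{Czerosec} shows that the regularisation is still a barrier, and Section \ref{Highersec} completes the proof. Theorem \ref{sharptheorem} is proved in Section \ref{Examplesec}.

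\section{Preliminary estimates}\label{Prelimsec}
Constants $C$ are independent of $t$, and $t$ is always taken sufficiently small. Let $\mu_t$ be the probability measure proportional to $\omega_t^n$, and hence to $\Upsilon_t\wedge\overline{\Upsilon}_t$. We use three known facts.
\begin{enumerate}
\item[(F1)] Over compact subsets of a face $\sigma$, the measure $\mu_t$ is $(c_\sigma+o(1))\,dx$ times the Haar probability measure of the tori. Here $c_\sigma>0$ and $\sum_\sigma c_\sigma\mathrm{vol}(\sigma)=1$. Also $|\int\Upsilon_t\wedge\overline\Upsilon_t|$ is comparable to $T^n$ \cite{BJ}.
\item[(F2)] There is $\delta_0>0$ such that $\int_{X_t}e^{-\delta_0\rho/T}d\mu_t\leq C$ for every $\beta$-plurisubharmonic $\rho$ on $X_t$ with $\sup\rho=0$ \cite{LiS}.
\item[(F3)] If $\beta+\spbp\rho>0$ and $(\beta+\spbp\rho)^n=F\omega_t^n$ with $\|F\|_{L^2(\mu_t)}\leq2$, then $\osc\rho\leq C_0T$. This is Ko{\l}odziej's estimate for the form $\beta/T$. Its constant depends only on $n$ and on the constants in the analogue of (F2) for $F\mu_t$ (see \cite{LiF,LiS}), which the Cauchy-Schwarz inequality controls.
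\end{enumerate}

Put $\vt=\frac{n\pi}{2}-\hth\in(0,\pi)$ and, as in \cite{Pin}, let $\Omega_t=\chi_t-\cot\vt\,\omega_t$. In terms of the eigenvalues $\kappa_j$ of $\Omega_t$, Equation \eqref{dhym} reads
\begin{gather}
\sum_j\vt_j=\vt,\qquad \vt_j:=\arccot(\cot\vt+\kappa_j)\in(0,\pi).
\label{angles}
\end{gather}
In particular $\Omega_t>0$. Write $\omega_t=\beta+\spbp\phi_t$ and $\Omega_t=\Omega_0+\spbp\phi'_t$, where $\Omega_0$ is a fixed form on $\cX$ and $\sup\phi_t=\sup\phi_t'=0$. In the polydisc of a face, fix potentials $b$ of $\beta$ and $b'$ of $\Omega_0$. Then $b+\phi_t$ and $b'+\phi_t'$ are plurisubharmonic potentials of $\omega_t$ and $\Omega_t$. By (F1) and (F2), their rescalings are bounded above and bounded in $L^1_{loc}$. We pass to a subsequence along which they converge in $L^1_{loc}$. Since the periods in $y$ tend to zero, the limits are convex functions of $x$. We call them $\varphi$ and $\psi-\cot\vt\,\varphi$.

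Let $e$ denote the Euclidean K\"ahler form in the coordinates \eqref{coords}. The $d\zeta_j$ form a frame of the relative logarithmic cotangent bundle of $\cX$. So the forms $e$ of different polydiscs are uniformly equivalent on compact subsets of the overlaps. Moreover, each point of $X_t$ in a compact subset of a polydisc is the centre of an $e$-ball of uniform radius. Balls are taken on the universal cover of the tori.

\begin{lemma}
On compact subsets of each polydisc, $|t|^Ce\leq\omega_t\leq|t|^{-C}e$, and the first derivatives of the coefficients of $\omega_t$ are bounded by $|t|^{-C}$.
\label{polylem}
\end{lemma}
\begin{proof}
The Chern-Lu inequality for $(X_t,\omega_t)\to(\cX,\beta)$ gives $\Delta(\log\tr_{\omega_t}\beta-C\phi_t)\geq\tr_{\omega_t}\beta-Cn$. By (F3), it follows that $\tr_{\omega_t}\beta\leq Ce^{C\osc\phi_t}\leq|t|^{-C'}$. We also have $\beta\geq C^{-1}|t|^2e$, and $\omega_t^n/e^n$ lies between two powers of $|t|$. Hence $\Lambda^{-1}e\leq\omega_t\leq\Lambda e$ with $\Lambda=|t|^{-C}$.

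Let $S$ be the squared $\omega_t$-norm of the Christoffel symbols $\Gamma$. For a Ricci-flat metric, Calabi's computation gives $\Delta S=|\nabla\Gamma|^2+|\bar\nabla\Gamma|^2$ and $\Delta\tr_e\omega_t\geq\Lambda^{-1}S$. If $\tau$ is a cutoff function on a ball of uniform radius, then $\Delta(\tau^2S)\geq-C\Lambda S$. So $\tau^2S+C\Lambda^2\tr_e\omega_t$ is subharmonic, and $S\leq C\Lambda^3$ at the centre.
\end{proof}

Fix a smooth radial probability density $k(\xi)$ on $\C^n$ which is positive exactly on the open unit ball. For a plurisubharmonic function $w$ put
$$M_rw(\zeta)=\int w(\zeta+r\xi)k(\xi)\,d\xi,\qquad \nu_w(\zeta,r)=r\partial_rM_rw(\zeta).$$
As $r$ decreases to zero, $\nu_w(\zeta,r)$ decreases to the Lelong number of $w$ at $\zeta$. In terms of the Euclidean Laplacian,
\begin{gather}
C^{-1}r^{2-2n}\int_{B_{r/2}(\zeta)}\Delta w\leq\nu_w(\zeta,r)\leq Cr^{2-2n}\int_{B_r(\zeta)}\Delta w .
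\label{slope}
\end{gather}

\begin{lemma}
Let $w_t$ be plurisubharmonic functions over a face, whose rescalings converge in $L^1_{loc}$ to a convex function $\bar w(x)$.
\begin{enumerate}
\item The rescalings of $M_1w_t$ converge to $\bar w$ locally uniformly.
\item If $\bar w$ is differentiable at $x_0$ and $c>0$, then $\nu_{w_t}(\cdot,1)\leq c$ over a fixed neighbourhood of $x_0$ for all small $t$.
\end{enumerate}
\label{tubelem}
\end{lemma}
\begin{proof}
The averages $\bar w_t(x)$ of $\hat w_t$ in $y$ are convex and converge locally uniformly to $\bar w$. A ball of radius $r\geq1$ meets at most $Cr^n$ fundamental domains for the periods. Therefore \eqref{slope} and the divergence theorem give, for $\zeta$ over $x$,
$$\nu_{w_t}(\zeta,r)\leq Cr\,\osc_{B_{r/T}(x)}\nabla\bar w_t .$$
Taking $r=1$ proves (2), because limits of subgradients are subgradients. Integrating in $\log r$ gives $0\leq M_{\epsilon T}w_t-M_1w_t\leq C\epsilon T$. The rescaling of $M_{\epsilon T}w_t$ converges locally uniformly to $M_\epsilon\bar w$. Letting $\epsilon\to0$ proves (1).
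\end{proof}

\section{Strict subsolutions touching the solution}\label{Subsec}
We often drop the subscript $t$, and we treat two cases together.
\begin{itemize}
\item \emph{Case I.} $\Omega=\omega_t$ and $\gamma=\beta$, and $\cD$ is the set of semipositive $(1,1)$-forms.
\item \emph{Case II.} $\Omega=\Omega_t$ and $\gamma=\omega_t+\beta$, and $\cD$ is the set of $(1,1)$-forms whose angles, defined as in \eqref{angles}, satisfy $\sum_{k\neq j}\vt_k\leq\vt$ for every $j$.
\end{itemize}
In Case II, the interior of $\cD$ is the subsolution condition of \cite{CJY}, and it contains $\Omega$. By Cauchy interlacing, a form is in $\cD$ if and only if its restriction to every complex hyperplane lies in
$$\mathcal C=\Big\{B\text{ Hermitian of size }n-1:\ \sum_j\arccot(\cot\vt+\kappa_j(B))\leq\vt\Big\}.$$
This set is convex \cite{Yuan}. So in both cases $\cD$ is closed and convex, consists of semipositive forms, and is preserved by adding semipositive forms. A closed positive current is said to be in $\cD$ if its absolutely continuous part is in $\cD$ almost everywhere. As $\cD$ is cut out by linear inequalities with continuous coefficients, this condition passes to weak limits on a fixed $X_t$.

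For a closed real $(1,1)$-form $\Theta$, put
$$\Pi(\Theta)=\frac{1}{\sin\vt}\,\mathrm{Im}\Big(e^{-\I\hth}\big(\omega+\I(\Theta+\cot\vt\,\omega)\big)^n\Big)=\frac{\sin(\vt-\sum_j\vt_j)}{\sin\vt\,\prod_j\sin\vt_j}\,\omega^n ,$$
where $\vt_j$ are the angles of $\Theta$. Thus $\Pi(\Omega_t)=0$. The derivative of $\Pi$ is the wedge product with a closed $(n-1,n-1)$-form, whose eigenvalues are positive multiples of $\sin(\vt-\sum_{k\neq j}\vt_k)$. It is semipositive on $\cD$ and positive in the interior. Hence $\Pi$ is monotone on $\cD$. Moreover, if $\Theta$ and $\Theta+\spbp f$ are smooth forms in $\cD$ and $\Phi$ is smooth and nondecreasing, integration by parts gives
\begin{gather}
\int_{X_t}\Phi(f)\big(\Pi(\Theta+\spbp f)-\Pi(\Theta)\big)\leq0 .
\label{monotone}
\end{gather}
We need the following form of an existence theorem of Chen.

\begin{lemma}[Chen \cite{Chen}]
There is $\epsilon_0>0$, depending only on $n$ and $\vt$, with the following property. Suppose $\Omega$ solves \eqref{angles} on a compact K\"ahler manifold $(X,\omega)$, and $G>-\epsilon_0$ is smooth with $\int G\omega^n=0$. Then there is a smooth $f$, unique up to a constant, such that $\Omega+\spbp f$ is in the interior of $\cD$ and $\Pi(\Omega+\spbp f)=G\omega^n$.
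\label{chenlem}
\end{lemma}
\begin{proof}
Uniqueness follows from the integration by parts above with $\Phi(f)=f$. For $n\geq4$, existence is \cite[Proposition 5.5]{Chen}, with $\Omega$ as the subsolution. For $n<4$, take the product with a flat torus of dimension $4-n$, carrying a constant form whose angles have a sum less than $\pi-\vt$. Apply the case $n=4$ with $\vt$ increased by this sum. By uniqueness the solution is translation invariant, and on invariant functions the two operators $\Pi$ differ by a positive constant factor.
\end{proof}

\begin{proposition}
In both cases, for every small $\eta>0$ there is a quasi-plurisubharmonic function $h\leq0$ on $X_t$ such that
\begin{gather}
\Omega-2\eta\gamma+\spbp h\in\cD,\qquad \int e^hd\mu_t\geq1-C\eta .
\label{touch}
\end{gather}
The constant $C$ and the range of $\eta$ are independent of $t$.
\label{touchprop}
\end{proposition}
\begin{proof}
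We use an exponential penalty, as in Berman's approach to envelopes \cite{Ber}. In Case I, the Aubin-Yau theorem \cite{Yau} solves $(\omega-2\eta\beta+\spbp h)^n=e^h\omega^n$. The maximum principle gives $h\leq0$, and integration gives $\int e^hd\mu_t=(1-2\eta)^n$.

In Case II we do not know that the smaller class contains a smooth subsolution. We therefore stay in the class of $\Omega$ and force a pole. Choose a non-zero section $s$ of some power $L^{2m}$ on $X_t$, and a metric on $L^{2m}$ with curvature form $m\gamma$. For $\epsilon\geq0$ put
$$q_\epsilon=\frac{2\eta}{m}\log(|s|^2+\epsilon),\qquad \gamma_\epsilon=2\eta\gamma+\spbp q_\epsilon\geq0 .$$
Fix $\epsilon>0$. We have $\Pi(\Omega+\gamma_\epsilon)\geq0$. The number
$$I_\eta=1-\frac{\int\Pi(\Omega+\gamma_\epsilon)}{\epsilon_0\int\omega^n}$$
depends only on cohomology classes, and $1-C\eta\leq I_\eta\leq1$. Take $\eta$ so small that $I_\eta>0$.

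Let $S_\tau$ be the heat semigroup of $\omega$. The $\Omega$-plurisubharmonic functions of mean zero form a compact convex subset of $L^1$. Given such a function $f$, let $G_f$ be the multiple of $e^{f-q_\epsilon}$ with $\int G_fd\mu_t=I_\eta$. Lemma \ref{chenlem} provides a unique $\tilde f$ of mean zero with
$$\Pi(\Omega+\spbp\tilde f)=\Pi(\Omega+\gamma_\epsilon)+\epsilon_0(S_\tau G_f-1)\omega^n .$$
The map $f\mapsto S_\tau G_f$ is continuous from $L^1$ to $C^\infty$. So $f\mapsto\tilde f$ is continuous, by the implicit function theorem and uniqueness. Schauder's theorem gives a fixed point $f_\tau$. We add a constant to it so that $G_{f_\tau}=e^{f_\tau-q_\epsilon}$.

Now $\Omega+\gamma_\epsilon+\spbp(f_\tau-q_\epsilon)=\Omega+\spbp f_\tau+2\eta\gamma$. Hence \eqref{monotone} and the monotonicity of $\Pi$ give
$$\int\Phi(f_\tau-q_\epsilon)\big(S_\tau e^{f_\tau-q_\epsilon}-1\big)d\mu_t\leq0$$
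for nondecreasing $\Phi\geq0$. Take $\Phi$ bounded, and positive exactly on $(0,\infty)$. The normalisation keeps $f_\tau$ in a compact subset of $L^1$. Let $f^\epsilon$ be a limit as $\tau\to0$. Then $\int\Phi(f^\epsilon-q_\epsilon)(e^{f^\epsilon-q_\epsilon}-1)d\mu_t\leq0$. Therefore
$$f^\epsilon\leq q_\epsilon,\qquad\int e^{f^\epsilon-q_\epsilon}d\mu_t=I_\eta,\qquad\Omega+\spbp f^\epsilon\in\cD .$$
By dominated convergence, $f^\epsilon$ cannot tend to $-\infty$ as $\epsilon\to0$, and a limit $f^0$ has the same three properties with $\epsilon=0$. Put $h=f^0-q_0\leq0$. Away from $\{s=0\}$ we have $\Omega-2\eta\gamma+\spbp h=\Omega+\spbp f^0$. Being bounded above, $h$ extends across $\{s=0\}$, and it satisfies \eqref{touch}.
\end{proof}

\section{Regularisation of subsolutions}\label{Regsec}
We first describe $\cD$ by linear inequalities. Let $V=(v_1,\dots,v_{n-1})$ be a tuple of $(1,0)$-vectors at a point. Let $s_1,\dots,s_{n-1}$ be its singular values with respect to $\omega$, and let $|V|^2=\sum s_j^2$. In Case II put
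\begin{gather}
H(V)=\inf\Big\{\sum_{j=1}^{n-1}s_j^2(\cot\vt_j-\cot\vt):\ \vt_j>0,\ \sum_{j=1}^{n-1}\vt_j\leq\vt\Big\},
\label{defH}
\end{gather}
and in Case I put $H=0$. Since $\mathcal C$ is convex and unitarily invariant, \eqref{defH} is the infimum of $\sum s_j^2B_{j\bar j}$ over $B\in\mathcal C$. Consequently,
\begin{gather}
\Theta\in\cD\iff\sum_k\Theta(v_k,\bar v_k)\geq H(V)\ \text{ for all }V.
\label{linear}
\end{gather}
The function $H$ is homogeneous of degree two and nondecreasing in each $s_j$, and $0\leq H(V)\leq C|V|^2$.

\begin{lemma}
There is $K=K(n,\vt)$ such that $H(V)+K|V|^2$ is a convex function of $V$.
\label{convexlem}
\end{lemma}
\begin{proof}
We may assume that we are in Case II with $n\geq3$, since otherwise $H=0$. When all $s_j>0$ the infimum is attained. By the convexity of $\mathcal C$, minimisers are characterised by the Lagrange conditions
$$s_j=\ell\sin\vt_j,\qquad\sum\vt_j=\vt,\qquad\ell>0 .$$
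At such a point $H=\ell^2\sum\sin\vt_j(\cos\vt_j-\cot\vt\sin\vt_j)$. This is smooth on the product of $\{\ell>0\}$ with the \emph{closed} simplex $\{\vt_j\geq0,\ \sum\vt_j=\vt\}$. At $\ell=1$, the Jacobian of $(\ell,\vt_j)\mapsto s$ is, up to sign,
$$J=\sum_j\sin\vt_j\prod_{k\neq j}\cos\vt_k .$$
We claim that $J>0$ on the closed simplex. This is clear if all $\vt_j<\frac\pi2$. If $\vt_1\geq\frac\pi2$, the other angles have sum $\vt-\vt_1<\frac\pi2$. The superadditivity of the tangent then gives
$$\frac{J}{\prod_{k>1}\cos\vt_k}=\sin\vt_1+\cos\vt_1\sum_{k>1}\tan\vt_k\geq\sin\vt_1+\cos\vt_1\tan(\vt-\vt_1)=\frac{\sin\vt}{\cos(\vt-\vt_1)}>0 .$$
By compactness and homogeneity, $H$ has bounded second derivatives in $s$ on the open orthant. So for large $K$, the function $H+K|s|^2$ is convex, symmetric and nondecreasing in each variable on the closed orthant. By Ky Fan's inequalities, such a function of the singular values is convex in $V$.
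\end{proof}

For a plurisubharmonic function $w$ and constants $R>0$, $0<c<1$, define
\begin{gather}
w^{R,c}(\zeta)=\inf_{0<r\leq R}\Big(M_rw(\zeta)+\frac{r^2}{R^2}-c\log\frac rR\Big).
\label{kiselman}
\end{gather}
This function is upper semicontinuous. It equals $-\infty$ where the Lelong number of $w$ exceeds $c$.

\begin{lemma}
Suppose that $\spbp w\in\cD$ near the closed ball $B_R(\zeta)$, and that the Lelong number of $w$ at $\zeta$ is less than $c$. In Case II, suppose also that
\begin{gather}
\omega\geq(1-c)\,\omega(\zeta)\ \text{ on }B_R(\zeta),\qquad KR^2\omega(\zeta)\leq e .
\label{small}
\end{gather}
Then $w^{R,c}$ is smooth near $\zeta$, and $\spbp w^{R,c}+Cc\gamma\in\cD$ at $\zeta$, where $C=C(n,\vt)$.
\label{kiselmanlem}
\end{lemma}
\begin{proof}
The infimum is attained at the unique $r\in(0,R)$ with $\nu_w(\zeta,r)+2r^2/R^2=c$. This $r$ depends smoothly on $\zeta$ by the implicit function theorem. Regard the bracket in \eqref{kiselman} as a function of $(\zeta,s)\in\C^n\times\C$, with $r=|e^s|$:
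$$\int w(\zeta+e^s\xi)k(\xi)\,d\xi+\frac{|e^s|^2}{R^2}-c\,(\mathrm{Re}\,s-\log R).$$
The Levi form $\mathcal L$ of $w^{R,c}$ is the Schur complement of the $s\bar s$ entry in the Levi form of this function. So there is a complex linear functional $l$ such that, with $\Theta=\spbp w$,
$$\mathcal L(v,\bar v)=\int\Theta_{\zeta+r\xi}\big(v+l(v)\xi,\overline{v+l(v)\xi}\big)k(\xi)\,d\xi+\frac{|l(v)|^2}{R^2}.$$
This settles Case I. In Case II, compute $H$ and norms with respect to $\omega(\zeta)$. Given $V$, put $E_\xi=(l(v_1)\xi,\dots,l(v_{n-1})\xi)$. Discarding the singular part of $\Theta$ and using \eqref{linear} and \eqref{small}, we get
$$\sum_k\mathcal L(v_k,\bar v_k)\geq(1-c)\int\big(H(V+E_\xi)+K|E_\xi|^2\big)k(\xi)\,d\xi .$$
The mean of $E_\xi$ is zero. By Lemma \ref{convexlem} and Jensen's inequality, the right side is at least $(1-c)H(V)\geq H(V)-Cc|V|^2$. Now apply \eqref{linear} again.
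\end{proof}

In Case I, let $R\leq1$ be a small constant depending only on the polydiscs. In Case II, let $R=|t|^A$. By Lemma \ref{polylem}, we can fix $A$ so large that \eqref{small} holds in every chart, for each fixed $c$ and all small $t$.

Fix $\eta$, and let $h$ be as in Proposition \ref{touchprop}. Let $p$ be a smooth local potential of $\Omega-2\eta\gamma$, and put $w=p+h$. The function $w^{R,c}-p$ depends on the chart but not on the choice of $p$. By Siu's theorem \cite{Siu}, the Lelong numbers of the functions $h$, for all $t$ in our sequence, form a countable set. We always choose $c$ outside this set.

We call an upper semicontinuous function $g$ with values in $[-\infty,\infty)$ an \emph{$\eta$-subsolution} if, at every point where it is finite, it is touched from below by a smooth function $\tilde g$ with $\Omega-\eta\gamma+\spbp\tilde g\in\cD$ at that point. The gluing in the next proof is in the spirit of \cite{BK}.

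\begin{proposition}
If $c$ is sufficiently small in terms of $\eta$, then there is an $\eta$-subsolution $g$ on $X_t$ which equals $w^{R,c}-p+O(1)$ over compact subsets of the faces.
\label{glueprop}
\end{proposition}
\begin{proof}
Choose finitely many polydiscs, and open sets $W_a'\Subset W_a$ relatively compact in them, such that the $W_a'$ cover the central fibre. Include the polydiscs of the faces, with their centres in the corresponding $W_a'$. Let $g_a$ be the function $w^{R,c}-p$ computed in the $a$-th chart.

We claim that $g_a\leq g_b+C_1c$ on $W_a\cap W_b$, with $C_1$ independent of $c$ and $t$. Both sides are $-\infty$ where the Lelong number exceeds $c$. At any other point, let $r$ be the minimiser in the chart $b$. Then $\nu_w(\cdot,r)\leq c$ there. By \eqref{slope}, the mass of $\spbp w$ on the ball $B^b_{r/2}$ is at most $Ccr^{2n-2}$. By the local $\partial\bar\partial$-lemma with $L^1$ estimates, we can choose $p$ so that the mean of $|w|$ on $B^b_{r/4}$ is at most $Cc$. The charts are uniformly equivalent, so $B^a_{\delta r}\subset B^b_{r/4}$ for a uniform $\delta\in(0,1)$. Hence
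$$M^a_{\delta r}w\leq M^b_{r/4}w+Cc\leq M^b_rw+Cc .$$
Using the radius $\delta r$ in \eqref{kiselman} proves the claim.

Choose smooth functions $\tau_a:\cX\to[-1,0]$, equal to $0$ on $W_a'$ and to $-1$ near $\partial W_a$. Put
$$g=\max_a\big(g_a+2C_1c\,\tau_a\big),$$
where the maximum is over the $W_a$ containing the given point. By the claim, the $a$-th term can be omitted near $\partial W_a$. So $g$ is upper semicontinuous, and $g=g_a+O(1)$ on $W_a$. Since $\beta$ is K\"ahler on $\cX$, we have $\spbp\tau_a\geq-C\beta$. By Lemma \ref{kiselmanlem}, each term $\tilde g$ of the maximum is smooth where it is finite, and satisfies $\Omega-(2\eta-Cc)\gamma+\spbp\tilde g\in\cD$. It suffices to take $Cc\leq\eta$.
\end{proof}

\section{The $C^0$ estimate}\label{Czerosec}
The next lemma says that an $\eta$-subsolution which is nonpositive in measure is nonpositive everywhere, to leading order. The use of an auxiliary Monge-Amp\`ere equation follows Chen-Cheng \cite{CC} and Guo-Phong-Tong \cite{GPT}.

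\begin{lemma}
Fix $\eta>0$. Let $O_t\subset X_t$ be open. Let $g_t$ be upper semicontinuous on $\overline{O}_t$ and an $\eta$-subsolution on $O_t$. Suppose that $g_t\leq o(T)$ on $\partial O_t$, and that $\mu_t\{g_t\geq\delta T\}\to0$ for every $\delta>0$. Then $g_t\leq o(T)$ on $O_t$.
\label{domlem}
\end{lemma}
\begin{proof}
We first note that $\Omega\leq C_\eta\omega$ at any point where $\Omega-\eta(\gamma-\beta)\in\cD$. This is trivial in Case I. In Case II, let $\vt_1\leq\dots\leq\vt_n$ be the angles of $\Omega$. Since $\vt/n\leq\vt_n<\vt$, subtracting $\eta\omega$ from $\Omega$ increases $\vt_n$ by at least some $c_\eta>0$. Hence $\vt_2+\dots+\vt_n+c_\eta\leq\vt$. By \eqref{angles}, $\vt_1\geq c_\eta$, which is the required bound.

Fix $\delta\in(0,\eta)$ and $N>(C_\eta/\delta)^n$. For small $t$ there is a smooth $F>0$ with $\int Fd\mu_t=1$ and $\|F\|_{L^2(\mu_t)}\leq2$, such that $F\geq N$ on the compact set $\{g_t\geq\delta T\}$. By Yau's theorem we can solve $(\beta+\spbp\rho)^n=F\omega^n$ with $\sup\rho=0$. By (F3), $\rho\geq-C_0T$.

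Suppose that $g_t\geq\delta T$ at a maximum point of $g_t+\delta\rho$. This point is then interior. There $\spbp(\tilde g+\delta\rho)\leq0$, and therefore
$$\Omega-\eta(\gamma-\beta)-\delta(\beta+\spbp\rho)\in\cD .$$
It follows that $\delta(\beta+\spbp\rho)\leq\Omega\leq C_\eta\omega$. This contradicts $F\geq N$. Hence $g_t\leq(1+C_0)\delta T$ on $O_t$ for small $t$, and $\delta$ is arbitrary.
\end{proof}

On each face, let $u$ be the potential of $\Omega$ chosen in Section \ref{Prelimsec}, and let $v$ be the limit of its rescalings. Thus $v=\varphi$ in Case I, and $v=\psi-\cot\vt\,\varphi$ in Case II. We take
$$p=u-2\eta b\ \text{ in Case I},\qquad p=u-2\eta(2b+\phi_t)\ \text{ in Case II}.$$
The rescalings of $p$ are bounded above by (F3). They converge in $L^1_{loc}$ to $\bar p=v$ and $\bar p=v-2\eta\varphi$ respectively. By \eqref{touch}, we have $w\leq p$ and $\mu_t\{w<p-1\}\leq C\eta$. For small $\eta$, (F1) shows that the rescalings of $w$ do not tend to $-\infty$ on any face. Passing to a subsequence, they converge in $L^1_{loc}$ to a convex function $\bar w\leq\bar p$. The contact set $E_\eta=\{\bar w=\bar p\}$ satisfies
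\begin{gather}
\mathrm{vol}(\sigma\setminus E_\eta)\leq C\eta .
\label{contact}
\end{gather}

Let $U_I\subset\sigma$ be the largest open set over which the rescaled potentials of $\omega_t$ converge in $C^\infty_{loc}$ and $D^2\varphi>0$.

\begin{proposition}
For almost every $x_0\in E_\eta$ in Case I, and almost every $x_0\in E_\eta\cap U_I$ in Case II, there is a quadratic polynomial $q(x)$ such that
\begin{gather}
\lim_{r\to0}\ \limsup_{t\to0}\ r^{-2}\sup_{B_r(x_0)+\I\R^n}|\hat u_t-q|=0 .
\label{flat}
\end{gather}
\label{czeroprop}
\end{proposition}
\begin{proof}
Almost every $x_0\in E_\eta$ is a density point at which $v$, $\varphi$ and $\bar w$ are twice differentiable. At such a point,
\begin{gather}
\bar p-\bar w=o(|x-x_0|^2).
\label{order}
\end{gather}
Let $q$ be the second order Taylor polynomial of $v$ at $x_0$. The upper bound for $\hat u_t-q$ follows from $u\leq M_1u$ and Lemma \ref{tubelem}. We prove the lower bound.

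Let $g$ be as in Proposition \ref{glueprop}. Over compact subsets of the faces,
\begin{gather}
g\leq M_1w-p+O(1)\leq M_1w-w+O(1).
\label{inmeasure}
\end{gather}
The rescaling of the right side tends to zero in $L^1_{loc}$. By (F1), Lemma \ref{domlem} applies with $O_t=X_t$. Therefore, over compact subsets of the faces,
\begin{gather}
w^{R,c}-p\leq o(T).
\label{first}
\end{gather}

By Lemma \ref{tubelem}, $\nu_w(\cdot,1)\leq c$ over a neighbourhood of $x_0$. There we have $M_rw\geq M_1w+c\log r$ for $r\leq1$. In Case I the radius $R$ is fixed, so $w^{R,c}\geq M_1w-O(1)$ over this neighbourhood. Then \eqref{first} and Lemma \ref{tubelem} give $\hat u_t\geq\bar w-o(1)$ uniformly near $x_0$. Together with \eqref{order}, this proves \eqref{flat}.

In Case II the radius $R=|t|^A$ is too small for this, and we regularise once more. Fix a ball $B=B_d(x_0)\Subset U_I$ and a small $\lambda>0$. Choose $c$ so small that, in addition, $cA\leq\lambda d^2$. Over $B$, the form $\omega_t$ is at most $CT^{-1}e$, and it varies by a factor $1+O(T^{-1})$ on unit balls. So \eqref{small} holds there with radius $1$. Also $\spbp(T|x-x_0|^2)\leq C\omega_t$ over $B$. By Lemma \ref{kiselmanlem},
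$$g'=w^{1,c}-p-\lambda T|x-x_0|^2$$
is an $\eta$-subsolution over $B$ if $\lambda$ and $c$ are small enough. It satisfies \eqref{inmeasure}. From \eqref{kiselman} we see that $w^{1,c}\leq w^{R,c}+cAT$. So \eqref{first} gives $g'\leq o(T)$ over $\partial B$. By Lemma \ref{domlem}, $g'\leq o(T)$ over $B$.

Near $x_0$ we have $w^{1,c}\geq M_1w$, and the rescalings of $u-p$ converge uniformly to $2\eta\varphi$. Hence
$$\hat u_t\geq v-(\bar p-\bar w)-\lambda|x-x_0|^2-o(1)$$
uniformly over a neighbourhood of $x_0$. The neighbourhood depends on $\lambda$ and $c$, but not on $t$. As $\lambda$ is arbitrarily small, \eqref{order} gives \eqref{flat}.
\end{proof}

\section{Higher order estimates and proof of Theorem \ref{maintheorem}}\label{Highersec}
We use Savin's small perturbation theorem \cite{Sav} in the following form. Let $F(z,N)$ be nondecreasing in the symmetric matrix $N$, with $F(z,0)=0$. Suppose that it is uniformly elliptic and bounded in $C^2$ for $|N|\leq\delta$. Then a solution of $F(z,D^2f)=0$ in the unit ball with $\sup|f|\leq\epsilon$ satisfies $\|f\|_{C^{2,1/2}(B_{1/2})}\leq\delta$. Here $\epsilon>0$ depends only on these data and the dimension.

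\begin{lemma}
If \eqref{flat} holds at $x_0$, where $x_0\in U_I$ in Case II, then $\hat u_t$ converges in $C^\infty$ over a neighbourhood of $x_0$.
\label{savinlem}
\end{lemma}
\begin{proof}
Write the equation for $\hat u_t$ as $F_t(z,D^2\hat u_t)=0$, where $z=x+\I y$. Let $N^{1,1}$ denote the Hermitian part of a real Hessian $N$. In Case II, take
$$F_t(z,N)=\sum_j\arctan(\cot\vt+\kappa_j)-\hth ,$$
where $\kappa_j$ are the eigenvalues of $N^{1,1}$ with respect to the complex Hessian of the rescaled potential of $\omega_t$. In Case I, the function $G_t=\det(\hat u_{t,j\bar k})$ is the squared modulus of a holomorphic function. By (F1) it converges uniformly, and hence smoothly, to a positive constant. Take
$$F_t(z,N)=\sup\{s:\ N^{1,1}-s\,\mathrm{Id}>0,\ \det(N^{1,1}-s\,\mathrm{Id})\geq G_t(z)\}.$$
In both cases $F_t$ is smooth and strictly elliptic. Near $z=x_0$ it converges locally smoothly to an operator $F$ with the same properties.

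The functions $f_{t,r}(z)=r^{-2}(\hat u_t-q)(x_0+rz)$ solve $F_t(x_0+rz,D^2q+D^2f)=0$ in the unit ball. They tend to zero uniformly when first $t\to0$ and then $r\to0$. Touching them from both sides by small paraboloids shows that $F(x_0,D^2q)=0$. By the implicit function theorem, for small $r$ and $t$ the same equation has a solution $f^0_{t,r}$ with zero boundary values, which tends to zero in $C^{4,1/2}$. Savin's theorem applies to $f_{t,r}-f^0_{t,r}$, for one fixed small $r$ and all small $t$. This gives a uniform $C^{2,1/2}$ bound for $\hat u_t$ near $x_0$, and the Schauder estimates bound all higher derivatives. By periodicity the bounds hold for all $y$.
\end{proof}

We can now finish the proof. Take $\eta=1/i$ for all large integers $i$. By a diagonal argument, pass to a subsequence along which the limits $\bar w$ exist for all $i$, in both cases and on all faces.

Consider Case I. By Proposition \ref{czeroprop} and Lemma \ref{savinlem}, the rescaled potentials of $\omega_t$ converge smoothly near almost every point of each $E_\eta$. The limit $\varphi$ is convex, and $\det D^2\varphi$ is a positive constant there, depending only on the face. By \eqref{contact}, the open set $U_I$ has full measure.

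The same three statements in Case II now show that the rescaled potentials of $\Omega_t$ converge smoothly over an open set $U\subset U_I$ of full measure. So do those of $\chi_t=\Omega_t+\cot\vt\,\omega_t$. Equation \eqref{dhym} passes to the limit on $U$, and Theorem \ref{lyztheorem} gives the last assertion of Theorem \ref{maintheorem}. \qed

\section{Singular limits on K3 surfaces}\label{Examplesec}
In this section we prove Theorem \ref{sharptheorem}. Let $Y_t=\C^*/t^{4\Z}$, which is the universal elliptic curve with level four structure near a cusp. Let $X_t$ be the Kummer surface of $Y_t\times Y_t$.

Triangulate $\R^2$ by the lines on which $x_1$, $x_2$ or $x_1+x_2$ is an integer. Mumford's construction \cite{Mum} gives a projective semistable model of $Y_t\times Y_t$ whose dual complex is this triangulation modulo $4\Z^2$. The involution $-1$ preserves no edge or triangle, and no edge joins a vertex to its image. Blowing up the sixteen fixed sections and taking the quotient therefore gives a projective semistable model $\cX$ of $X_t$. Let $L$ be ample on $\cX$. The triangle $\sigma=\{x_1,x_2>0,\ x_1+x_2<1\}$ is a face, and its coordinates $z_1,z_2$ are those of $(\C^*)^2$.

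Given a disc $B\subset\sigma$, choose coprime positive integers $m_1,m_2$ such that the ray through $(m_1,m_2)$ contains a closed segment $I\subset B$ of positive length. The subgroup $\{(z^{m_1},z^{m_2})\}$ of $Y_t\times Y_t$ descends to a smooth rational curve $Z\subset X_t$, so $Z^2=-2$. For rational $s$ with $0\leq s<s_0=\frac12L\cdot Z$, put $L_s=L+sZ$. Then $L_s^2\geq L^2$ and $L_s\cdot Z=2(s_0-s)$. By the Nakai-Moishezon criterion, $L_s$ is ample on $X_t$. Put
$$\alpha_s=\sqrt{L^2/L_s^2}\;2\pi c_1(L_s).$$
The Ricci-flat metric $\chi_t\in\alpha_s$ satisfies $\chi_t^2=\omega_t^2$. This is \eqref{dhym} with $\hth=\frac\pi2$, and here $\Omega_t=\chi_t$. Let $u_t$ be its potential over $\sigma$.

The classes $\alpha_s$ have representatives on $\cX$ bounded independently of $s$. By (F2), all the limits $\psi$, for all $s$, are therefore bounded in $L^1_{loc}(\sigma)$. By Theorem \ref{maintheorem}, they are convex, with Monge-Amp\`ere measure at least a fixed positive multiple of $dx$. The convex functions with these bounds form a compact set. By a theorem of Alexandrov \cite{Ale}, in dimension two none of them is affine on a segment. Fix a smooth function $0\leq\tau\leq1$, not identically zero, supported in the interior of $I$. Compactness gives
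\begin{gather}
\int_I\tau''\psi\geq c_0>0,
\label{strict}
\end{gather}
where the derivatives are taken along $I$ and $c_0$ is independent of $s$ and of the limit.

Suppose that, for some $s$, a limit $\psi$ is differentiable at every point of $I$. Apply Lemma \ref{polylem} to a multiple of the polarisation $L_s$. Any two models agree away from $t=0$, so their metrics differ by at most a power of $|t|$. Hence $\chi_t\leq|t|^{-C}e$ over $B$. For large $A$ and $R=|t|^A$, this gives $0\leq M_Ru_t-u_t\leq1$. By Lemma \ref{tubelem}, over $I$ we also have
$$0\leq M_1u_t-M_Ru_t\leq AT\,\nu_{u_t}(\cdot,1)=o(T).$$
Therefore $\hat u_t\to\psi$ uniformly over $I$.

The curve $Z$ contains an annulus lying over $I$. We integrate $\tau\,\spbp u_t$ by parts on this annulus and let $t\to0$. By \eqref{strict},
$$4\pi(s_0-s)\geq\int_Z\chi_t\geq c_1c_0,$$
where $c_1>0$ depends only on $m_1$ and $m_2$. This is impossible when $s$ is close to $s_0$. For such $s$, the class $\alpha=\alpha_s$ has the required property. \qed

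\begin{remark}
Take the product with $Y_t$, and add its flat form to both $\omega_t$ and $\chi_t$. This gives the same behaviour on three-folds, with $\hth=\frac{3\pi}{4}$.
\end{remark}

\begin{remark}
We have not shown that $\psi$ is independent of the subsequence. Nor does Theorem \ref{maintheorem} produce a closed special Lagrangian in a compact mirror. By Theorem \ref{sharptheorem}, the section need not extend continuously even across points near which the limit metric is smooth.
\end{remark}

\end{document}
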